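\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\DD}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\varepsilon}
\newcommand{\mb}{\mathbf 1}
\newcommand{\sg}{\mathsf g}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\en}[1]{|\!|\!|#1|\!|\!|}

\title[Gravitating point masses with noise at the collisional scale]{Propagation of chaos for gravitating point masses with noise at the collisional scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ particles in $\R^3$ that interact through the Newton or Coulomb force, with no cut-off, and whose velocities carry a Brownian noise with diffusion coefficient as small as $(\log N)^A/N$. Up to the power of the logarithm, this is the diffusion that the particles produce by their own encounters. For independent initial data with Gaussian tails, with no smallness assumption, we prove propagation of chaos in total variation towards the Vlasov--Poisson equation on every bounded time interval. The main case is the attractive one, where we also show that the probability of a singularity tends to zero.
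\end{abstract}

\maketitle

\section{Introduction}

Let $N$ identical particles have phases $Z^i=(X^i,V^i)\in\R^6$ that obey
\begin{equation}\label{par}
dX^i_t=V^i_t\,dt,\qquad dV^i_t=\frac1N\sum_{j\ne i}K_{r_N}(X^i_t-X^j_t)\,dt+\sqrt{2\sigma_N}\,dB^i_t .
\end{equation}
The $B^i$ are independent Brownian motions, and
\[
K_r(x)=\xi\,\frac{x}{(|x|\vee r)^3},\qquad \xi=-1\ \text{(gravitation)}\quad\text{or}\quad \xi=1\ \text{(electrostatics)}.
\]
The physical force corresponds to $r_N=0$. The solution is then defined up to the time $\zeta_N\in(0,\infty]$ at which the smallest distance between particles tends to zero. If $\sigma_N\to0$ and $r_N\to0$, the expected limit is the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=K_0*\rho,\qquad \rho=\int f\,dv .
\end{equation}

Hauray and Jabin \cite{HJ} obtained the mean-field limit for forces less singular than $|x|^{-1}$. For the force $K_r$ without noise, Lazarovici and Pickl \cite{LP} allowed $r_N=N^{-\delta}$ with $\delta<1/3$, and Feistl-Held and Pickl \cite{FP} reached $\delta<5/12$. Carrillo, Choi and Salem \cite{CCS}, whose paper is our starting point, treated $\delta<1/3$ with a fixed noise; see also \cite{HLP}.

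Several recent works dispense with the cut-off. With a fixed noise and a repulsive force, Bresch, Jabin and Soler \cite{BJS} settled dimension two for short times. Dimension three was obtained by Feng and Wang \cite{FW} for short times and by Jiang and Wu \cite{JW} for all times. The duality method covers square integrable forces \cite{BDJ} and the planar Coulomb force \cite{DJ}, with or without noise. Nam and Nguyen \cite{NN} reach every singularity strictly weaker than Coulomb's in dimension three, with $\sigma_N=N^{-a}$ and $1/2<a<1$. Finally, He and Lin \cite{HL1,HL2} prove the limit for $r_N=\sigma_N=0$ and both signs, on a short interval determined by the initial density.

Our aim is to treat the exact gravitational force for arbitrary times with as little noise as possible. There is a natural scale for comparison. According to the classical theory of relaxation \cite{Ch}, encounters alone make the velocities diffuse with a coefficient of order $\log N/N$. We reach this scale up to a power of $\log N$.

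We assume that the probability density $f_0$ has the form
\begin{equation}\label{H}
f_0(x,v)=h_0(x,v)\,e^{-\kappa_1|x|^2-\kappa_2|v|^2},\qquad \kappa_1,\kappa_2>0,\quad h_0\in C_b^\infty(\R^6),\quad \inf h_0>0 .
\end{equation}
Such densities are dense in $L^1$ among all probability densities. We write $\mu^N_t=\frac1N\sum_i\delta_{Z^i_t}$. We denote by $P^{N,k}_t$ the law of $(Z^1_t,\dots,Z^k_t)$, which is sent to a cemetery point if $\zeta_N\le t$.

\begin{theorem}\label{main}
There is an absolute constant $A$ with the following property. Let $\xi=\pm1$ and $T>0$, let $f_0$ satisfy \eqref{H}, and let $f$ be the solution of \eqref{VP}. Let the $Z^i_0$ be independent with law $f_0$, and independent of the noise. Suppose that for large $N$
\[
\frac{(\log N)^A}{N}\le\sigma_N\le N^{-2/3},\qquad 0\le r_N\le N^{-1/2}.
\]
Then, as $N\to\infty$, we have $\PP(\zeta_N\le T)\to0$,
\begin{equation}\label{TV}
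\sup_{t\le T}\ \sup_{k\le N/(\log N)^5}\ \big\|P^{N,k}_t-f_t^{\otimes k}\big\|_{\rm TV}\to0,
\end{equation}
and
\begin{equation}\label{LLN}
\sup_{t\le T}\ \sup_{|\varphi|\le1}\ \PP\Big(\zeta_N>t,\ \Big|\int\varphi\,d(\mu^N_t-f_t)\Big|\ge\frac{(\log N)^3}{\sqrt N}\Big)\to0 .
\end{equation}
\end{theorem}

The theorem falls short of the central problem of the subject, which is the case $\sigma_N=r_N=0$ for arbitrary times. Our small parameter is $(N\sigma_N)^{-1/2}$, so the method stops at $\sigma_N=1/N$. We also use the lower bound in \eqref{H}, and we give no rate for the exceptional probability.

The proof has four steps.
\begin{itemize}
\item We smooth the force at distance $1/(RN)$, for a large constant $R$. We also absorb trajectories at a rate $\Gamma$ that penalizes bound pairs and triple encounters.
\item We expand the absorbed law around $f^{\otimes N}$ and factor out the correlations produced by two-body scattering. The remaining hierarchy is controlled for a short time by a weighted energy inequality, which includes a Morawetz estimate.
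\item An interpolation argument joins the short intervals. It also shows that the absorbed mass tends to zero.
\item A backward two-particle equation shows that the probability that some pair reaches distance $1/(RN)$ is $O(1/R)+o(1)$.
\end{itemize}

Several ingredients come from earlier work. The closest is \cite{NN}, to which we owe the use of a Morawetz estimate for noise close to $1/N$; estimates of this type go back to \cite{CKSTT}. Energy weights on the hierarchy are from \cite{BJS}. The use of a bounded dual solution to pass from short to long times is from \cite{BDJ}. The expansion around a product is that of \cite{PPS,LNSS}, and factoring out two-body scattering is standard for Bose gases \cite{BOS}. A backward two-particle equation is also used in \cite{CLT}.

The main contribution is the treatment of attraction at the Coulomb singularity. For $\xi=-1$ the Gibbs factor $e^{1/(N|x|)}$ is not integrable, the force enters the Morawetz identity with the wrong sign, and bound pairs never separate. The absorption compensates for the last two defects while removing almost no mass. The fourth step deals with the first.

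Section \ref{s2} contains the weights and the two-particle estimates. Section \ref{s3} proves Theorem \ref{main}, except for the bound on close encounters, which is the subject of Section \ref{s4}. An inequality for pair creation is proved in the appendix.

\section{Preliminaries}\label{s2}

Fix $R\ge1$ and put $r=r_N\vee(RN)^{-1}$, $K=K_r$ and $\sigma=\sigma_N$. The \emph{regularized system} is \eqref{par} with the force $K$. We have $K=-\xi\nabla\phi$, where $\phi=1/|x|$ for $|x|\ge r$ and
\[
|x||K(x)|\le\frac1{|x|\vee r}\le\phi(x)\le\frac{3}{2(|x|\vee r)} .
\]
We use the parameters
\[
\ell=\log N,\quad m=\lfloor\ell^8\rfloor,\quad \e=(N\sigma)^{-1/2},\quad \gamma=\e^{1/10},\quad S=N^{1/20},\quad b=S/N .
\]
The hypotheses give $N^{-1/60}\le\gamma\le\ell^{-A/20}$, $\sqrt N\sigma\le\e$ and $\sqrt\sigma\le\e$.

Constants $C,c>0$ depend on $f_0,T,R$, and constants $C_0$ only on $f_0,T$. The number $N$ is always large. We write $X\lesssim Y$ if $X\le C\ell^pY$ with an absolute exponent $p$. Finitely many such exponents occur, and none depends on $A$. We choose $A$ so large that each quantity shown below to be $\lesssim\gamma^{1/4}$ tends to zero.

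For two phases we write $x_{ij}=x_i-x_j$ and $u_{ij}=v_i-v_j$, or simply $x,u$ for the pair $(1,2)$. Also $K_{ij}=K(x_{ij})$ and $\jp z=(1+|z|^2)^{1/2}$.

\subsection{The limit equation}
By the theorem of Lions and Perthame \cite{LPe}, equation \eqref{VP} with data \eqref{H} has a global solution whose field is bounded on bounded time intervals. Hence $f\le C_0e^{-|z|^2/C_0}$ on $[0,T+1]$. The usual propagation of regularity along characteristics shows that the solution is unique and that the spatial derivatives of $E$ and $\rho$ are bounded. With $\Phi=\xi|\cdot|^{-1}*\rho$, the functions $|x||E|$, $\Phi$ and $\partial_t\Phi$ are bounded as well. Set
\begin{gather*}
\beta=2(\kappa_2+\kappa_1t^2),\qquad M=\exp\big(-\kappa_1|x-tv|^2-\kappa_2|v|^2-\beta\Phi\big),\\
\DD=\partial_t+v\cdot\nabla_x+E\cdot\nabla_v-\sigma\Delta_v .
\end{gather*}
Then $\nabla_v\log M=2\kappa_1tx-\beta v$. The derivative of $\log M$ along a characteristic is $2\kappa_1tx\cdot E-\partial_t(\beta\Phi)$, which is bounded. Therefore
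\begin{equation}\label{fM}
\begin{gathered}
C_0^{-1}M\le f\le C_0M,\qquad |\DD M|\le C_0(1+\sigma|z|^2)M,\\
|\nabla\log f|+|\nabla^2\log f|\le C_0\jp z,\qquad \DD f=-\sigma\Delta_vf .
\end{gathered}
\end{equation}
Put $E_r=K*\rho$ and $e=E_r\cdot\nabla_vf$. Since $K-K_0$ is odd, $|E_r-E|\le Cr^2\le C\sigma$. The nonlocal part of the linearized Vlasov operator is
\[
\mathcal Ah(z_1)=\nabla_vf(z_1)\cdot\int K_{12}\,h(z_2)\,dz_2 .
\]
It is bounded on $L^2(1/M)$, also when its kernel is replaced by its absolute value, because $|K|\le|x|^{-2}\in L^1+L^\infty$.

The singularity of the force will be measured with the pair weight
\[
\omega(z_1,z_2)=1+\frac{(|u|\wedge1)^2}{|x|\vee r}\,\mb_{|x|\le1}.
\]
Since $|u|^{-2}$ is locally integrable, we have uniformly in $z_1$
\begin{equation}\label{Kint}
\int\frac{|K_{12}|^2}{\omega}M^{1/2}dz_2\le C\ell,\qquad \int\omega M^{1/2}dz_2\le C,\qquad \int|K_{12}|^2M^{1/2}dz_2\le CN .
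\end{equation}

\subsection{Absorption}
The function
\[
\Xi=\frac{|u|}b\,\mb\big\{b\le|x|\le2b,\ N|x\times u|\le5\jp u/\sqrt R\big\}
\]
counts crossings of a small shell with small angular momentum. For fixed $u$ it is supported in a cylinder of length $4b$, so
\begin{equation}\label{Xi}
\int\Xi\,dx\le\frac{C_0\jp u^2}{N^2R\,|u|}.
\end{equation}
Let $\mathcal H=\{|x|\le1,\ (|u|\wedge1)^2|x|\le\ell^{10}/N\}$ be the set of strongly interacting pairs. Define
\begin{align*}
\Gamma_1(z)&=N^3|z|^2\mb_{|z|\ge\ell},\\
\Gamma_2(z_1,z_2)&=\frac\gamma N|K_{12}|\mb_{\mathcal H}+\frac N{S^4}\mb_{|x|\le2b}+\Xi\,\mb_{|u|^2\le\gamma},\\
\Gamma_3(z_1,z_2,z_3)&=\frac{S^6}N|K_{12}|\mb_{|x_{13}|\le2b}.
\end{align*}
For any finite family of phases, $\Gamma$ denotes the sum of $\Gamma_1,\Gamma_2,\Gamma_3$ over all ordered tuples of distinct members of the family.

\begin{lemma}\label{lG}
For $p\le3$ and every nonempty $I\subset\{1,\dots,p\}$,
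\[
\int\Gamma_p\prod_{i\in I}NM^{1/2}(z_i)\,dz_i\lesssim\gamma\big(1+\Gamma((z_j)_{j\notin I})\big).
\]
\end{lemma}
\begin{proof}
For $p=1$ the integral is at most $e^{-c\ell^2}$. For $p=2$, use \eqref{Xi} and $\int|x|^{-2}(1\wedge s/|x|)^{3/2}dx\le Cs$ to get
\[
\int\Gamma_2M^{1/2}dz_2\le CN^{-2}(\gamma\ell^{10}+S^{-1}+\gamma)\lesssim\gamma N^{-2}.
\]
For $p=3$ and $I=\{2\}$ the integral is at most $CS^6\mb_{|x_{13}|\le2b}\le CS^{10}N^{-1}\Gamma_2(z_1,z_3)$. For every other $I$ it is at most $CS^9/N$, since $|K|\le CN^2$.
\end{proof}

Let $Z_t\in\R^{6N}$ solve the regularized system. Its \emph{absorbed law} $F_t$ is defined by $\int\varphi F_t=\E[\varphi(Z_t)\exp(-\int_0^t\Gamma(Z_s)ds)]$. It solves
\begin{equation}\label{Liou}
\partial_tF+\sum_i(v_i\cdot\nabla_{x_i}-\sigma\Delta_{v_i})F+\frac1N\sum_{i\ne j}K_{ij}\cdot\nabla_{v_i}F+\Gamma F=0 .
\end{equation}
The solution operator $\mathcal P_{t,s}$ of \eqref{Liou} is a contraction on $L^1$.

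\subsection{Weights and the energy inequality}
For $n\le3m$ let
\[
\DD_n=\partial_t+\sum_{i\le n}\big(v_i\cdot\nabla_{x_i}+E(x_i)\cdot\nabla_{v_i}-\sigma\Delta_{v_i}\big)+\frac1N\sum_{i\ne j}K_{ij}\cdot\nabla_{v_i}.
\]
For $N^{-2}\le s\le1$ put $a_s(x)=\sum_\delta(|x|^2+\delta^2)^{1/2}$, summed over the dyadic numbers $\delta\in[s,1]$. The Hessian of a summand is at least $\delta^2(|x|^2+\delta^2)^{-3/2}$. Thus
\begin{equation}\label{as}
|\nabla a_s|\le C_0\Big(\ell\wedge\frac{|x|}s\Big),\qquad \nabla^2a_s\ge\frac{\mb_{|x|\le1}}{C_0(|x|\vee s)} .
\end{equation}
Define a capped potential energy and a Morawetz functional by
\begin{gather*}
p_i=\frac1N\sum_{j\ne i}\phi(x_{ij}),\qquad \Theta=\frac\xi2\sum_i(p_i\wedge2R),\\
\mathcal M=\eta\sum_{i<j}\frac{u_{ij}}{\jp{u_{ij}}}\cdot\nabla a_r(x_{ij}),\qquad \eta=\frac\gamma{m^2\ell^2}.
\end{gather*}
Note that $|\mathcal M|\le1$. Our weights are
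\[
W_n^0=M^{\otimes n}e^{-\beta\Theta},\qquad W_n=(2+\mathcal M)W_n^0 .
\]

\begin{lemma}\label{lW}
With $\theta=c\eta$ we have
\begin{gather}
C^{-1}W_n\otimes M\le W_{n+1}\le C\,W_n\otimes M,\label{ratio}\\
\DD_nW_n\ge\Big(\theta\sum_{i<j}\omega(z_i,z_j)-Cn-\tfrac12\Gamma\Big)W_n,\label{super}\\
\DD_2W_2^0\ge-C_0\big(1+\sigma|z_1|^2+\sigma|z_2|^2+\phi/N\big)W_2^0 .\label{super2}
\end{gather}
\end{lemma}
\begin{proof}
Call $i$ saturated if $p_i\ge2R$. Adding a particle at $y$ changes $\Theta$ by at most $R+\frac1N\sum\phi(x_i-y)$, where the sum is over unsaturated $i$. Let $i_0$ be the unsaturated index nearest to $y$. Every other unsaturated $i$ satisfies $|x_{ii_0}|\le2|x_i-y|$, hence $\phi(x_i-y)\le3\phi(x_{ii_0})$. The change is therefore at most $R+\frac32R+3p_{i_0}\le9R$. This proves \eqref{ratio}.

Next,
\[
\frac{\DD_nW_n^0}{W_n^0}=\sum_i\frac{\DD M}M(z_i)-\beta'\Theta+\frac{\kappa_1t}N\sum_{i\ne j}K_{ij}\cdot x_{ij}-\frac\beta{2N}\sum_{i\ \rm saturated}\ \sum_{j\ne i}K_{ij}\cdot u_{ij}.
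\]
If $n=2$, no index is saturated, and \eqref{super2} follows. In general, an unsaturated $i$ contributes at most $C$ to the third term. A saturated $i$ contributes at most $\frac CN\sum_j(1+|K_{ij}|\jp{u_{ij}})$ to the last two. Since each term of $p_i$ is at most $\frac32R$, a saturated $i$ has two neighbours within distance $3n/N\le2b$. So for each $j$ there is $k\ne i,j$ with $|x_{ik}|\le2b$. If $|u_{ij}|\le2\ell$, then $|K_{ij}|\jp{u_{ij}}/N$ is $o(1)\Gamma_3(z_i,z_j,z_k)$. Otherwise it is $O(N^{-2})(\Gamma_1(z_i)+\Gamma_1(z_j))$. Thus $\DD_nW_n^0\ge-(Cn+\Gamma/4)W_n^0$.

For the factor $2+\mathcal M$, \eqref{as} gives
\[
\sum_iv_i\cdot\nabla_{x_i}\mathcal M\ge c\eta\sum_{i<j}(\omega(z_i,z_j)-1),\qquad |\nabla_{v_i}\mathcal M|+|\Delta_{v_i}\mathcal M|\le C\eta n\ell .
\]
The terms that contain $E$ or $\sigma$ are at most $Cn+\Gamma/8$. The pair forces contribute at most $C\eta n\ell\sum|K_{ij}|/N$. Outside $\mathcal H$ we have $|K|/N\le\ell^{-10}\omega$, and $n\ell^{-9}\to0$, so the positive term absorbs this part. Inside $\mathcal H$ the first term of $\Gamma_2$ absorbs it, because $\eta n\ell=o(\gamma)$. As $\eta n^2\le1$, we obtain \eqref{super}.
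\end{proof}

For a function $g$ of $n$ phases, set
\begin{gather*}
\|g\|^2=\int\frac{g^2}{W_n},\qquad \|g\|_\Gamma^2=\int(1+\Gamma)\frac{g^2}{W_n},\\
\en g^2=\|g\|_\Gamma^2+\sum_{i<j}\int\omega(z_i,z_j)\frac{g^2}{W_n}+\sigma\int\Big|\nabla_v\frac g{W_n}\Big|^2W_n .
\end{gather*}
Since $\jp z^2\lesssim1+\Gamma_1$, we have $\sqrt\sigma\|\nabla_vg\|\lesssim\en g$. With $\psi=g/W_n$,
\[
\DD_n(g\psi)=2\psi\DD_ng-\psi^2\DD_nW_n-2\sigma W_n|\nabla_v\psi|^2 .
\]
Hence, by \eqref{super}, a solution of $(\DD_n+\Gamma)g=s$ satisfies
\begin{equation}\label{energy}
\frac d{dt}\|g\|^2+\theta\en g^2+\|g\|_\Gamma^2\le C(n+1)\|g\|^2+2\int\frac{sg}{W_n}.
\end{equation}
For fixed $N$ this is a linear kinetic Fokker--Planck equation with a bounded Lipschitz force and a nonnegative potential. We use its standard variational theory (see for example \cite{De}). For sources in the dual of $L^2_t(\en\cdot)$, it provides existence, uniqueness, and the energy and duality relations.

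\subsection{Two-body scattering}
Put $Q=-K_{12}\cdot(\nabla_{v_1}-\nabla_{v_2})(f\otimes f)$. For a function $H(z_1,z_2)$, let $[H]$ be the norm of the operator on $L^2(\R^6)$ with kernel $|H|/\sqrt{M\otimes M}$.

\begin{lemma}\label{l2}
There is $\tau_0\in(0,1)$ such that the following holds on every interval $[t_0,t_0+\tau]$ with $t_0\le T$ and fixed $\tau\le\tau_0$, with constants independent of $\tau$. There is a symmetric function $G(t,z_1,z_2)$ with $G(t_0)=0$ and $\int G\,dz_2=0$ such that
\begin{equation}\label{Gb}
|G|\le CN\,M\otimes M,\qquad \int\frac{G^2}{M(z_2)}dz_2\le C\ell^6M(z_1)^{3/2},\qquad [G]\le C\tau,
\end{equation}
and $\int\en G^2dt\lesssim\gamma^{-2}$. Moreover,
\begin{equation}\label{Geq}
\DD_2G=Q+e\otimes f+f\otimes e+s_0+\operatorname{div}_vs_1,
\end{equation}
where $\|s_0\|\le C\sigma$, $\|s_1\|\lesssim N^{-1/2}$ and $\int\|\operatorname{div}_vs_1\|^2dt\le N^3$.
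\end{lemma}
\begin{proof}
Write $\Gamma'=\Gamma_1(z_1)+\Gamma_1(z_2)$, and solve $(\DD_2+\Gamma')\hat G=Q$ with $\hat G(t_0)=0$. We estimate $\hat G$ and then center it.

\emph{Step A: a uniform bound.} We have
\[
(\DD_2+\Gamma')(Nf\otimes f+\hat G)=N(\Gamma'-\sigma\Delta_v)(f\otimes f),
\]
which is bounded by $CN(1+\Gamma')W^0_2$. By \eqref{super2}, a multiple of $Ne^{Ct}W_2^0$ is a supersolution. Hence $|\hat G|\le CNM\otimes M$. This bound is sufficient for \eqref{Gb} where $|z_1|\vee|z_2|\ge\ell$.

\emph{Step B: a single passage.} Let $|z_1|,|z_2|\le\ell$ and $w=|x|+|u|$. Run the two-particle diffusion of $\DD_2$ backwards from $(t,z_1,z_2)$, and let $s$ be the elapsed time. Let $y(s)$ be the relative position for the same noise but without the mutual force. Let $s'$ be the first time at which one of the two Brownian motions has modulus $\ell$, or $t-t_0$ if this is smaller. Let $s''$ be the minimum of $s'$ and the first time at which $|y|\le d_0:=\ell^2/(Nw^2)$.

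Suppose that $w\ge C\sqrt\sigma\ell$ and $s''>0$. If $\tau_0$ is small, then on $[0,s']$ we have $w/2\le|y|+|\dot y|\le2w$, and $\dot y$ oscillates by at most $w/100$. Let $d\ge d_0$ be the minimum of $|y|$ on $[0,s'']$, attained at $s_*$. By considering separately $|\dot y(s_*)|\ge w/4$ and $d\ge w/4$, we find
\[
|y(s)|\ge c(d+w|s-s_*|)\quad\text{on }[0,s''],\qquad \int_0^{s''}|y|^{-2}ds\le\frac C{dw}.
\]
As long as the true separation is at least $|y|/2$, Gronwall's lemma shows that the mutual force displaces each position by at most
\[
\frac CN\int_0^s\frac{s-\bar s}{|y(\bar s)|^2}\,d\bar s\le\frac CN\Big(\frac{|s-s_*|}{dw}+\frac\ell{w^2}\Big)\le\frac C\ell|y(s)| .
\]
So the separation stays above $|y|/2$ up to time $s''$. The velocities are displaced by at most $C/(Ndw)\le C/\ell$. Each particle thus stays within $C/\ell$ of its Vlasov characteristic, and by \eqref{fM} the value of $f$ along its path is at most $Cf(t,z_i)$.

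Call the outcome bad if $w<C\sqrt\sigma\ell$ or $\min_{[0,s']}|y|\le d_0$. The Feynman--Kac formula stopped at $s''$, together with Step A, gives
\begin{equation}\label{FK}
\frac{|\hat G|}{M\otimes M}\le C\jp{(z_1,z_2)}\,\E\Big[\mb_{w\ge C\sqrt\sigma\ell}\int_0^{s''}|y|^{-2}ds\Big]+CN\,\PP(\text{bad})+N^{-1}.
\end{equation}

\emph{Step C: integration in $z_2$.} For fixed $z_1$, noise and $s$, the map $z_2\mapsto(y(s),\dot y(s))$ preserves volume. By sampling times at spacing $D/\bar w$, we see that for $\bar w\ge C\sqrt\sigma\ell$
\[
\big|\{z_2:\ \bar w\le w\le2\bar w,\ \min\nolimits_{[0,s']}|y|\le D\}\big|\le CD^2\bar w^4 .
\]
(For $D\ge\bar w$ this is trivial.) Sum over dyadic $\bar w$ and $D$. The bad set has volume at most $C\ell^5N^{-2}+C\sigma^3\ell^6\le C\ell^6N^{-2}$. The square of the expression inside the expectation in \eqref{FK} has integral at most $C\ell^3$. This proves the second bound of \eqref{Gb} for $\hat G$. Volume preservation also gives $\int\jp{z_2}M^{1/2}|y(s)|^{-2}dz_2\le C$ for $s\le s'$. Schur's test then yields $[\hat G]\le C\tau+o(1)$.

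\emph{Step D: energy and centering.} By \eqref{Kint}, $|\int Q\hat G/W_2|\lesssim\en{\hat G}$. By Step A and Lemma \ref{lG}, $\int\Gamma\hat G^2/W_2\le1$. Now \eqref{energy} gives $\int\en{\hat G}^2dt\lesssim\gamma^{-2}$. Put $\bar G=\int\hat G\,dz_2$ and
\[
G=\hat G-\bar G\otimes f-f\otimes\bar G+\Big(\int\bar G\Big)f\otimes f .
\]
All the bounds pass to $G$ by the Cauchy--Schwarz inequality, \eqref{Kint}, and $\|\bar G\|\le C[\hat G]$. Finally,
\[
\DD\bar G=-e-\frac1N\operatorname{div}_{v}\int K_{12}\hat G\,dz_2-\int\Gamma'\hat G\,dz_2 .
\]
The terms with $\Gamma'$, and hence also $\int\bar G$, are $O(e^{-c\ell^2})$. We put them in $s_0$, together with the terms containing $\DD f$. What remains in $s_1$ is $N^{-1}(\int K\hat G\,dz_2)\otimes f$, $N^{-1}K\,\bar G\otimes f$ and their transposes. These are $\lesssim N^{-1/2}$ by the last bound in \eqref{Kint}. Their divergences are $\lesssim N\en{\hat G}$.
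\end{proof}

\section{Propagation of chaos: proof of Theorem \ref{main}}\label{s3}

\subsection{The hierarchy}
A \emph{sequence} $g=(g_n)_{n\ge0}$ consists of symmetric functions $g_n$ of $n$ phases; we call $n$ the level. The sequence is \emph{centered} if $\int g_n\,dz_n=0$ for all $n\ge1$. We use the commutative product
\[
(g\star h)_n=\sum_{J\subset\{1,\dots,n\}}g_{|J|}(z_J)\,h_{n-|J|}(z_{J^c})
\]
and its exponential $\exp_\star$. A single function is regarded as a sequence with one nonzero level. For a centered sequence $\sg$, put
\[
\Pi_k\sg=\sum_{J\subset\{1,\dots,k\}}N^{-|J|/2}\sg_{|J|}(z_J)\prod_{i\notin J}f(z_i),\qquad \|\sg\|_\lambda^2=\sum_n\frac{\lambda^{2n}}{n!}\int\frac{\sg_n^2}{f^{\otimes n}} .
\]
The dependence on time is implicit. The function $\Pi_k\sg$ is the $k$-th marginal of $\Pi_N\sg$. Its terms are orthogonal in $L^2(1/f^{\otimes k})$, so
\begin{equation}\label{orth}
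\|\Pi_k\sg\|_{L^1}\le\|\sg\|_{\sqrt{k/N}} .
\end{equation}

Apart from $\partial_t$, equation \eqref{Liou} is built from operators $O$ acting on $p\le3$ variables, which we call \emph{slots}. Each is summed over all assignments of distinct particles to its slots. The scaled marginals $\mathsf F_k=N^{k/2}F_k$ solve the BBGKY hierarchy $\LL\mathsf F=0$, where $O$ contributes
\begin{equation}\label{BBGKY}
\sum_{I\subset\{1,\dots,p\}}N^{-|I|/2}(N-k)_{|I|}\sum\int O\,\mathsf F_{k+|I|}\,dz_I
\end{equation}
to $(\LL\mathsf F)_k$. Here $(a)_j=a(a-1)\cdots(a-j+1)$. The slots in $I$ are integrated, and the inner sum assigns distinct indices in $\{1,\dots,k\}$ to the other slots. We let $\LL$ act on arbitrary sequences. At level $k=N$ it is the operator in \eqref{Liou}.

Let $\LL'$ be defined in the same way with $(N-1-k)_{|I|}$, and let $(\Lambda\mathsf F)_k=\int\mathsf F_{k+1}dz_{k+1}-\sqrt N\,\mathsf F_k$. Distinguishing whether or not $z_{k+1}$ occupies a slot, and using $(a)_j=(a-1)_j+j(a-1)_{j-1}$, we obtain
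\begin{equation}\label{inter}
\Lambda\LL=\LL'\Lambda .
\end{equation}

On an interval as in Lemma \ref{l2}, set $\mathcal E=\exp_\star(\sqrt Nf+G)$ and $H=(\mathcal A_1+\mathcal A_2)G$, where $\mathcal A_i$ acts on $z_i$. Then $\|H\|^2\le C\ell^6$ and $[H]\le C$.

\begin{lemma}\label{lH}
We have $\LL(\mathcal E\star g)=\mathcal E\star\tilde\LL g$, where
\begin{equation}\label{dress}
(\tilde\LL g)_n=\Big(\DD_n+\Gamma+\sum_{i\le n}\mathcal A_i\Big)g_n+(H\star g)_n+(\mathcal Rg)_n .
\end{equation}
The operator $\mathcal R$ changes the level by at most $9$. For $n\le2m$ and every symmetric function $h$ of $n$ phases,
\begin{equation}\label{Rb}
\Big|\int(\mathcal Rg)_n\frac h{W_n}\Big|\lesssim\sum_{|j-n|\le9}\Big(\e\big(\en{g_j}+\en G\|g_j\|\big)\en h+\gamma^{1/2}\|g_j\|_\Gamma\|h\|_\Gamma\Big).
\end{equation}
The same statements hold for $\LL'$.
\end{lemma}
\begin{proof}
Each component of $\mathcal E\star g$ is a sum of products of factors $\sqrt Nf$, factors $G$, and one factor $g_j$. In \eqref{BBGKY}, every slot belongs to one of these factors. The factors $\sqrt Nf$ and $G$ that contain no slot reassemble into $\mathcal E$. Multiplication by the level is a derivation for $\star$. It follows that the number $k$ in \eqref{BBGKY} becomes the operator
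\[
\mathsf kg=(ng_n)_n+(\sqrt Nf+2G)\star g,
\]
applied last.

Each resulting term involves a bounded number of variables, and the others are spectators. By \eqref{ratio} we may freeze the spectators and use the weight $M$ in each remaining variable. The number of terms is $\lesssim1$.

Write $\psi=h/W_n$. The adjoint of $\mathsf k$ multiplies $\psi$ by $n$ or integrates it against $\sqrt Nf$ or $G$. By the Cauchy--Schwarz inequality, the adjoint of $\mathsf k/N$ has norm $\lesssim N^{-1/2}$ for each of our three norms of $h$. So an integrated slot carries a factor $\sqrt N$, times an operator of norm $\lesssim1$.

\emph{Absorption terms.} If all slots belong to $g$ and none is integrated, we obtain $\Gamma g_n$. Every other term has the form $\int\Gamma_pX\psi'$. Here $X$ is the product of $g_j$ with the factors that contain slots, and $\psi'$ is $N^{|I|/2}$ times a test function independent of $z_I$. With $W$ the weight in all the variables present,
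\[
\Big|\int\Gamma_pX\psi'\Big|\le\Big(\int\Gamma_p\frac{X^2}W\Big)^{1/2}\Big(\int\Gamma_p\psi'^2\,W\Big)^{1/2}.
\]
In the first integral, each slot outside $g$ is integrated against at most $CNM^{1/2}$. For two slots in the same $G$ this follows from the first bound in \eqref{Gb}, and for a single slot in a $G$ from the second. In the second integral the same is true of each slot in $I$. Lemma \ref{lG} thus gives a factor $\lesssim\gamma$ in at least one of the two integrals. This is the last term of \eqref{Rb}.

\emph{Transport and force terms.} Write the one-particle operator as $\DD-E\cdot\nabla_v$. The force is $N^{-1}K_{12}\cdot\nabla_{v_1}$, and terms in which slot 1 is integrated vanish. The following cases are exhaustive.

(1) The action of $\DD$ on $g$, together with the force when both slots are in $g$ and neither is integrated, gives $\DD_ng_n$.

(2) The action of $\DD$ on $\sqrt Nf$ gives $-\sqrt N\sigma\Delta_vf\star g$, of size $\sqrt N\sigma\le\e$.

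(3) Consider the action of $\DD$ on $G$, together with the force when neither slot is integrated and the two slots are either in one $G$ or in two factors $\sqrt Nf$. This gives $(\DD_2G-Q)\star g$. By \eqref{Geq} it equals $e\star f\star g$, plus a term of size $\sigma+N^{-1/2}\sigma^{-1/2}\le2\e$.

(4) Let slot 2 be integrated and belong to $\sqrt Nf$. Together with $-E\cdot\nabla_v$, this gives $(E_r-E-\frac{\mathsf k}NE_r)\cdot\nabla_v$ acting on slot 1. If slot 1 is in $g$ or in a $G$, integration by parts gives the size $(\sigma+N^{-1/2})\sigma^{-1/2}\le2\e$. If it is in $\sqrt Nf$, we obtain $-f\star e\star g$, which cancels the term left in (3), and an error of size $\sqrt N\sigma+N^{-1/2}$.

(5) Let slot 1 belong to $\sqrt Nf$, and let slot 2 be integrated and belong to $g$ or to a $G$. This gives $(1-\mathsf k/N)(\sum_i\mathcal A_ig+H\star g)$.

(6) Let neither slot be integrated, and let exactly one belong to $\sqrt Nf$. The coefficient is $N^{-1/2}$. If that slot is slot 2, then \eqref{Kint} gives
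\[
\Big|\int\psi K_{12}f(z_2)\,dz_2\Big|^2\lesssim\int\omega\psi^2M(z_2)\,dz_2 .
\]
The derivative falls on $g$ or $G$ and costs $\sigma^{-1/2}$, so the size is $\e$. If that slot is slot 1, the derivative falls on $f$, and the same argument in $z_1$ gives $N^{-1/2}$.

(7) Let slot 2 be integrated, and let neither slot belong to $\sqrt Nf$. With $X$ as above, the term is $-N^{-1/2}\int\nabla_{v_1}\psi\cdot\int K_{12}X\,dz_2$, up to the factor $1-\mathsf k/N$. By \eqref{Kint},
\[
\Big|\int K_{12}X\,dz_2\Big|^2\lesssim\int\omega\frac{X^2}{M(z_2)}\,dz_2 .
\]
If both slots are in $g$, or both in one $G$, the right side is controlled by $\en{g_j}$ or by $\en G\|g_j\|$. Otherwise it is controlled by $\|g_j\|$, through the second bounds in \eqref{Gb} and \eqref{Kint}. The size is again $\e$.

(8) Let neither slot be integrated or belong to $\sqrt Nf$, and let the slots lie in different factors. One of these factors is a $G$. By \eqref{Gb} and the last bound in \eqref{Kint}, $\|K_{12}X\|\lesssim\sqrt N\|g_j\|$. Integration by parts gives the size $N^{-1}N^{1/2}\sigma^{-1/2}=\e$.

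Passing to $\LL'$ only replaces $\mathsf k$ by $\mathsf k+1$.
\end{proof}

\subsection{One time step}

\begin{proposition}\label{step}
There are $C_1\ge2$ and $\tau>0$, independent of $N$, with the following property. For $t_0\le T$ and $t\in[t_0,t_0+\tau]$ there is a linear map $U_{t,t_0}$ on centered sequences such that
\begin{gather}
\|U_{t,t_0}\sg\|_\lambda\le C_1e^{\lambda^4\ell^7}\|\sg\|_{C_1\lambda}\qquad\text{for }\ell^{-2}\le\lambda\le2,\label{Ua}\\
\|\Pi_NU_{t,t_0}\sg-\mathcal P_{t,t_0}\Pi_N\sg\|_{L^1}\le2^{-m/2}\|\sg\|_{2C_1}.\label{Ub}
\end{gather}
\end{proposition}
\begin{proof}
Consider the finite system
\begin{equation}\label{trunc}
(\tilde\LL g)_n=0\ \text{ and }\ g_n(t_0)=\sg_n\quad(n\le m),\qquad g_n=0\quad(n>m).
\end{equation}
We will set $U_{t,t_0}\sg=\exp_\star(G(t))\star g(t)$.

Let $\ell^{-2}\le\lambda_0\le\tau^{-1/2}$ and $\lambda(t)=\lambda_0e^{-C_2(t-t_0)/\tau}$. Multiply \eqref{energy} by $\lambda^{2n}/n!$ and sum over $n\le m$. The ratio of these weights at levels differing by at most $9$ is $\lesssim1$. Since $\e/\theta\lesssim\gamma^9$, half of the dissipation absorbs the terms \eqref{Rb}, up to a coefficient $\lesssim\e^2\theta^{-1}\en G^2$ in front of $\|g_n\|^2$. The time integral of this coefficient tends to zero.

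By \eqref{ratio} and Lemma \ref{lA}, the remaining terms give the coefficient
\[
2n\lambda'/\lambda+Cn(1+\lambda^2)+C(1+\lambda^4\ell^6).
\]
Its part proportional to $n$ is negative for a suitable $C_2$ independent of $\tau$. Gronwall's lemma gives
\begin{equation}\label{apr}
\sup_t\sum_n\frac{\lambda^{2n}}{n!}\|g_n\|^2+\int\sum_n\frac{\lambda^{2n}}{n!}\big(\theta\en{g_n}^2+\|g_n\|_\Gamma^2\big)dt\le Ce^{C\lambda_0^4\ell^6}\|\sg\|_{C\lambda_0}^2 .
\end{equation}
The same inequalities show that iteration around the diagonal operators $\DD_n+\Gamma$ is a contraction on short subintervals. So \eqref{trunc} has a unique solution.

This solution is centered. Indeed, put $g'_n=\int g_{n+1}dz_{n+1}$. Then $\Lambda(\mathcal E\star g)=\mathcal E\star g'$. By \eqref{inter}, $g'$ solves the system associated with $\LL'$, truncated at level $m-1$, with zero initial data. Hence $g'=0$. By \eqref{inter} again, the residual $s=\tilde\LL g$ is centered.

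To estimate the exponential, apply Lemma \ref{lA} to $h(a)=\exp_\star(aG)\star h$, which solves $\partial_ah=G\star h$ for $0\le a\le1$. Use a radius proportional to $e^{-Ca}$. Since $[G]\le C\tau$, this gives
\begin{equation}\label{exp}
\|\exp_\star(G)\star h\|_{\lambda/C}\le Ce^{C\lambda^4\ell^6}\|h\|_\lambda\qquad(\lambda\le\tau^{-1/2}).
\end{equation}
Each of \eqref{apr}, \eqref{exp} and the change of weight from $W_n$ to $f^{\otimes n}$ costs a constant factor in the radius, independent of $\tau$. Choose $C_1$ larger than the product of all these constants, and then $\tau=\tau_0\wedge(2C_1)^{-2}$. This proves \eqref{Ua}.

The residual $s$ lives on the levels $m+1,\dots,m+9$, and consists of terms of \eqref{dress} that raise the level. We estimate these without integrating by parts, using that $K$, $\Gamma_2$ and $\Gamma_3$ are bounded by powers of $N$. The function $\Gamma_1$ occurs only on $f$, on $G$, or in an integrated slot, so Gaussian decay controls it. Each term then has norm at most
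\[
N^C\big(\en{g_j}+(\en G+\|\operatorname{div}_vs_1\|)\|g_j\|\big).
\]
Since $\exp_\star(G)\star s$ vanishes up to level $m$, \eqref{apr} and \eqref{exp} give
\[
\int\|\exp_\star(G)\star s\|_1\,dt\le2^{-m}\int\|\exp_\star(G)\star s\|_2\,dt\le2^{-m}N^Ce^{C\ell^6}\|\sg\|_{2C_1}.
\]
At level $N$, Lemma \ref{lH} says that $\Pi_NU_{t,t_0}\sg$ solves \eqref{Liou} with the source $\Pi_N(\exp_\star(G)\star s)$. By \eqref{orth}, its initial value differs from $\Pi_N\sg$ by at most $2^{-m}\|\sg\|_2$ in $L^1$. Duhamel's formula and \eqref{orth} prove \eqref{Ub}.
\end{proof}

\subsection{Arbitrary times}
Let $t_j=j\tau$. Put $\sg(0)=(1,0,0,\dots)$ and $\sg(t)=U_{t,t_j}\sg(t_j)$ for $t_j<t\le t_{j+1}$. On each interval we write $\sg=\exp_\star(G)\star g$ as above. In particular, $\sg_0=g_0$, $\sg_1=g_1$ and $\sg_2=g_2+g_0G$, and these three are continuous in time. The number of intervals does not depend on $N$. So \eqref{Ua} and \eqref{apr}, with radii of order $\ell^{-2}$, give
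\begin{equation}\label{low}
\sup_{t\le T}\|\sg(t)\|_{\ell^{-2}}\le C,\qquad \sup_{t\le T}\|g_n\|^2+\int_0^T\big(\gamma\en{g_n}^2+\|g_n\|_\Gamma^2\big)dt\lesssim1\quad(n\le11).
\end{equation}
The equation at level zero is $\dot g_0=-(\mathcal Rg)_0$. Hence \eqref{Rb} gives
\begin{equation}\label{mass}
\int_0^T|\dot g_0|\,dt\lesssim\gamma^{1/2}.
\end{equation}

\begin{proposition}\label{glob}
For $t\le T$ and $0\le k\le N/\ell^4$, the marginals of the absorbed law satisfy
\[
\|F_k(t)-\Pi_k\sg(t)\|_{L^1}\le e^{-c\ell^8}.
\]
\end{proposition}
\begin{proof}
Shorten the last interval so that $t=t_J$, and write $U_j=U_{t_{j+1},t_j}$. Let $\varphi$ be a function of the first $k$ phases with $|\varphi|\le1$. On centered sequences at time $t_j$, define
\[
\Delta_j(h)=\int\varphi\,\mathcal P_{t,t_j}\Pi_Nh-\int\varphi\,\Pi_kU_{J-1}\cdots U_jh .
\]
Let $d_j(\lambda)$ be the norm of $\Delta_j$ dual to $\|\cdot\|_\lambda$. Then $d_J=0$.

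By \eqref{orth}, the first integral is at most $\|h\|_1$. By \eqref{orth} and \eqref{Ua}, the second is at most $C\|h\|_{C\ell^{-2}}$. Thus $d_j(1)\le C$. Next, Proposition \ref{step} gives
\[
d_j(2C_1)\le C_1e^{16\ell^7}d_{j+1}(2)+2^{-m/2}.
\]
The function $d_j(\lambda)^2$ is a power series in $\lambda^{-2}$ with nonnegative coefficients. H\"older's inequality therefore gives $d_j(2)\le d_j(1)^{1-\vartheta}d_j(2C_1)^\vartheta$, where $\vartheta=\log2/\log(2C_1)$. Since $m=\lfloor\ell^8\rfloor$, downward induction on $j$ yields $d_j(2)\le e^{-c\ell^8}$, with $c$ decreasing at each of the boundedly many steps. Evaluate $\Delta_0$ at $\sg(0)$.
\end{proof}

The last ingredient is proved in Section \ref{s4}.

\begin{proposition}\label{close}
If $r=1/(RN)$, then the regularized system satisfies
\[
\PP\Big(\min_{t\le T}\min_{i\ne j}|X^i_t-X^j_t|\le r\Big)\le\frac{C_0}R+o(1).
\]
\end{proposition}

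\begin{proof}[Proof of Theorem \ref{main}]
Fix $R$. By \eqref{mass} and Proposition \ref{glob},
\begin{equation}\label{surv}
\E\exp\Big(-\int_0^T\Gamma\,dt\Big)=\int F_T\to1 .
\end{equation}
The law of the regularized system dominates $F_t$. So the two differ by $o(1)$ in total variation, uniformly for $t\le T$.

For $k\le N/\ell^5$, \eqref{orth} and \eqref{low} give
\[
\|\Pi_k\sg-f^{\otimes k}\|_{L^1}\le|g_0-1|+C\ell^2\sqrt{k/N}\to0 .
\]
If $|\varphi|\le1$ and $\bar\varphi=\varphi-\int\varphi f_t$, then
\[
\int\Big(\frac1N\sum_i\bar\varphi(z_i)\Big)^2F_t\le\frac4N+\frac1N\Big|\int\bar\varphi^{\otimes2}\sg_2\Big|+4e^{-c\ell^8}\le\frac{C\ell^4}N .
\]
This proves \eqref{TV} and \eqref{LLN} for the regularized system.

If $r_N\ge1/(RN)$, that system is \eqref{par}. Otherwise, with the same initial data and noise, the two systems agree until some distance reaches $1/(RN)$. By Proposition \ref{close}, each of the three quantities in the theorem has upper limit at most $C_0/R$. Let $R\to\infty$.
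\end{proof}

\section{Close encounters and removal of the cut-off}\label{s4}

In this section $r=1/(RN)$. Put $\OO=\Xi\,\mb_{\gamma<|u|^2\le4\ell^2}$. We first show that $\OO$ detects every close encounter that is not absorbed.

\begin{lemma}\label{path}
Suppose that all initial distances exceed $2b$, that $|B^i_t|\le\ell$ for all $i$ and $t\le T$, and that
\[
\int_0^T\Gamma\,dt\le\frac14,\qquad \sum_{i<j}\int_0^T\OO(Z^i_t,Z^j_t)\,dt\le\frac14 .
\]
Then all distances in the regularized system exceed $r$ on $[0,T]$.
\end{lemma}
\begin{proof}
Suppose that a pair first reaches $|x|=r$ at time $t''$. Let $t'$ be the last earlier time with $|x|=2b$. The second term of $\Gamma_2$ gives $t''-t'\le S^4/N$.

Let $q(t)$ be the change of $u$ since $t'$ that is due to the noise and to the other particles. The definition of $\Gamma_3$ gives $|q|\le\frac14S^{-6}+4\sqrt{2\sigma}\,\ell\le S^{-6}$ on $[t',t'']$. With $\tilde u=u-q$,
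\[
\frac d{dt}\Big(|\tilde u|^2+\frac{4\xi\phi}N\Big)=-\frac4NK\cdot q,\qquad \frac d{dt}(x\times\tilde u)=q\times\tilde u .
\]
The first quantity varies by $O(S^{-2})$, and $\phi/N\le R$. Hence $\sup|\tilde u|\le|u(t)|+3\sqrt R$ for every $t\in[t',t'']$. Integrating the second identity backwards from $t''$, we obtain
\[
N|x\times u|(t)\le(R^{-1}+S^{-2})\big(|u(t)|+3\sqrt R\big)+2S^{-5}\le\frac{5\jp{u(t)}}{\sqrt R}.
\]
The pair crosses the shell $b\le|x|\le2b$, so $\int\Xi\,dt\ge1$. But $\Xi\le\OO+\Gamma$, which is a contradiction.
\end{proof}

Let $(Z_s)$ now be the two-particle diffusion in the field $E$, with mutual force $K/N$. Define
\[
\Psi(t,z_1,z_2)=N\,\E_{t,z_1,z_2}\int_t^T\OO(Z_s)\,e^{-\int_t^s\Gamma}\,ds\ \ge0 .
\]
This function solves the backward equation dual to $\DD_2+\Gamma$. That is, $\Psi(T)=0$ and
\begin{equation}\label{dual}
\frac d{dt}\int\Psi Y=\int\Psi\,(\DD_2+\Gamma)Y-N\int\OO Y .
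\end{equation}

\begin{lemma}\label{lPsi}
We have $\Psi\lesssim N\gamma^{-1/2}$ and $\sup_t\int\Psi W_2^0\le C_0/(NR)$. The function $h=\Psi W_2$ satisfies
\begin{equation}\label{Psib}
\sup_t\|h\|^2+\int_0^T\big(\|h\|_\Gamma^2+\gamma\en h^2\big)dt\lesssim\gamma^{-1/2}.
\end{equation}
Moreover, $|\int\Psi\,\mathcal A_iY|\lesssim\gamma^{3/4}\|Y\|$ for $i=1,2$ and every $Y$.
\end{lemma}
\begin{proof}
\emph{Step A: the uniform bound.} The energy $\mathsf e=|u|^2+4\xi\phi/N$ is conserved by the isolated two-body flow. Choose a smooth $\chi\ge0$ with $\chi(\mathsf e)=0$ for $\mathsf e\le\gamma/4$, $\chi(\mathsf e)=\mathsf e^{-1/2}$ for $\mathsf e\ge\gamma/2$, and $|\chi^{(j)}(\mathsf e)|\le C|\mathsf e|^{-1/2-j}$ for $j\le2$. Put
\[
\mathcal V=\chi(\mathsf e)\,u\cdot\nabla a_b(x).
\]
Since $\gamma S\gg\ell$, on the support of $\chi$ the quantities $|u|^2$ and $\mathsf e$ are comparable when $|x|\ge b$. When $|x|\le b$, \eqref{as} gives $|u||\nabla a_b|\le C(\sqrt{\mathsf e}+S^{-1/2})$. Hence $|\mathcal V|\le C\ell$.

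The derivative of $\mathcal V$ along the isolated flow is
\[
\chi(\mathsf e)\Big(u\cdot\nabla^2a_b\,u+\frac2NK\cdot\nabla a_b\Big).
\]
It is nonnegative for $|x|\le b$. This is clear if $\xi=1$. If $\xi=-1$, each summand $a$ of $a_b$ has $\nabla a=x/a$ and $\nabla^2a\ge1/(2a)$ there, while $\mathsf e\ge0$ implies $|u|^2\ge4|x\cdot K|/N$. For $b\le|x|\le1$ the bracket is at least $c|u|^2/|x|-C\ell/(N|x|^2)\ge c|u|^2/(2|x|)$. For $|x|\ge1$ it is at least $-C\ell/N$. So the derivative is at least $c\,\OO-1$ everywhere.

The field difference $E(x_1)-E(x_2)$ is $O(|x|\wedge1)$. Also $|\nabla_u\mathcal V|\lesssim\gamma^{-1/2}$ for $|x|\ge b$, and $|\nabla_u\mathcal V|\lesssim\gamma^{-3/2}$ for $|x|\le b$. Finally, $\sigma|\Delta_u\mathcal V|\lesssim\sigma\gamma^{-5/2}\le1$. It\^o's formula gives $\E\int\OO\,ds\lesssim\gamma^{-1/2}$ from every starting point.

\emph{Step B: integral bounds.} By \eqref{Xi}, $\int\OO W_2^0\le C_0/(N^2R)$. By \eqref{super2} and the second term of $\Gamma_2$, we have $\DD_2W_2^0\ge-(C_0+\Gamma/2)W_2^0$, with $C_0$ independent of $R$. Taking $Y=W_2^0$ in \eqref{dual} proves the bound on $\int\Psi W^0_2$. Taking $Y=W_2$ and using \eqref{super} gives
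\[
\iint(\theta\omega+\Gamma)\Psi W_2\le C/N .
\]
The equation for $\Psi^2$, tested against $W_2$, gives $\sigma\iint|\nabla_v\Psi|^2W_2\le C\|\Psi\|_\infty/N$. Together with Step A, these prove \eqref{Psib}.

\emph{Step C: the operator $\mathcal A$.} Fix $|z_2|\le\ell$. Let $y$ be the relative position on $[t,T+1]$ with the same noise and no mutual force, and let $\mathcal I=\int|y|^{-2}ds$. Volume preservation gives $\int\E\,\mathcal I\,M^{1/2}dz_1\le C$.

Suppose that $|z_1|\le\ell$, that the Brownian motions stay below $\ell$, and that $\mathcal I\le N^{1/3}$. Then $|\dot y|\le C\ell$, so $\min|y|\ge c\ell^{-1}N^{-1/3}$. The mutual force displaces the positions by at most $C\mathcal I/N\le CN^{-2/3}$, as long as the separation exceeds $|y|/2$. So the pair never reaches distance $2b$. By Markov's inequality and the strong Markov property,
\[
\bar\Psi(z_2):=\int\Psi\jp{z_1}M(z_1)\,dz_1\le CN^{-1/3}\|\Psi\|_\infty\qquad(|z_2|\le\ell).
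\]
Since $\int\bar\Psi M\lesssim1/N$, it follows that $\int\bar\Psi^2M\lesssim\gamma^{-1/2}N^{-1/3}$.

Now split the kernel $K$ of $\mathcal A_1$ at $|x|=\gamma$. The inner part has operator norm at most $C\gamma$, and contributes $\lesssim\gamma\cdot\gamma^{-1/4}\|Y\|$. On the outer part $|K|\le\gamma^{-2}$, so it contributes $\lesssim\gamma^{-9/4}N^{-1/6}\|Y\|\le\gamma\|Y\|$. The case $i=2$ is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close}]
Put $Y=Ng_0f\otimes f+\sg_2$. This function is continuous in time, $Y(0)=Nf_0\otimes f_0$, and
\[
\Pi_2\sg=Y/N+N^{-1/2}(g_1\otimes f+f\otimes g_1).
\]
By \eqref{Xi}, $\sup_{z_1}\int\OO f(z_2)\,dz_2\lesssim N^{-2}$. Since also $\OO\le N$, Proposition \ref{glob}, \eqref{low} and \eqref{dual} give
\begin{equation}\label{flux}
N^2\int_0^T\!\!\int\OO F_2=N\int\Psi(0)f_0\otimes f_0+\int_0^T\!\!\int\Psi\,(\DD_2+\Gamma)Y+o(1).
\end{equation}
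Where $|x|\ge1/N$ we have $f_0\otimes f_0\le C_0W_2^0$. The complementary region has probability $O(N^{-3})$. By Lemma \ref{lPsi}, the first term on the right of \eqref{flux} is at most $C_0/R+o(1)$.

On each time step, \eqref{Geq} and the equation \eqref{trunc} at level two give
\begin{align*}
(\DD_2+\Gamma)Y={}&(\dot g_0+g_0\Gamma)(Nf\otimes f+G)+g_0\big(e\otimes f+f\otimes e-N\sigma\Delta_v(f\otimes f)\big)\\
&+g_0(s_0+\operatorname{div}_vs_1)-(\mathcal A_1+\mathcal A_2)\sg_2-(\mathcal Rg)_2 .
\end{align*}
We test each term against $\Psi$ and integrate in time, using Lemma \ref{lPsi} and \eqref{low}.
\begin{itemize}
\item The term with $\dot g_0$ is $\lesssim\gamma^{1/2}$, by \eqref{mass} and $N\int\Psi M\otimes M\le C$.
\item The term with $\Gamma$ is $\lesssim\gamma^{-1/4}\gamma^{1/2}$, by the Cauchy--Schwarz inequality and Lemma \ref{lG}.
\item The terms with $e$ and $\Delta_v$ are $\lesssim N^{-1}+\sigma$.
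\item The terms with $s_0$ and $s_1$ are $\lesssim\e\gamma^{-3/4}$.
\item The term with $\mathcal A$ is $\lesssim\gamma^{3/4}$.
\item By \eqref{Rb}, the last term is $\lesssim\e\gamma^{-7/4}+\gamma^{1/4}$.
\end{itemize}
All of these tend to zero. So the left side of \eqref{flux} is at most $C_0/R+o(1)$.

By the definition of $F$ and Markov's inequality,
\[
\PP\Big(\int_0^T\Gamma\,dt\le\frac14,\ \sum_{i<j}\int_0^T\OO(Z^i_t,Z^j_t)\,dt>\frac14\Big)\le4e^{1/4}N^2\int_0^T\!\!\int\OO F_2\le\frac{C_0}R+o(1).
\]
The other hypotheses of Lemma \ref{path} fail with probability $o(1)$. This follows from \eqref{surv}, from the Gaussian tail of Brownian motion, and from $N^2b^3\to0$.
\end{proof}

\appendix
\section{An inequality for pair creation}

The following bound is standard in Bogoliubov theory. We include the proof because our weights are not products.

\begin{lemma}\label{lA}
Let $H(z_1,z_2)$ be symmetric. Let $w_n=W_n$ and $n_*\le3m$, or let $w_n=f^{\otimes n}$ and $n_*$ be arbitrary. For a sequence $g$ put $y_n^2=\frac{\lambda^{2n}}{n!}\int g_n^2/w_n$. Then
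\[
\sum_{n\le n_*}\frac{\lambda^{2n}}{n!}\int\frac{|(H\star g)_n\,g_n|}{w_n}\le C\sum_{n\le n_*}\Big(\lambda^4\|H\|^2+n\big(1+\lambda^2[H]\big)\Big)y_n^2 .
\]
\end{lemma}
\begin{proof}
Replace $g_n$ by $|g_n|/\sqrt{w_n}$ and $H$ by $|H|/\sqrt{M\otimes M}$. By \eqref{ratio} or \eqref{fM}, it suffices to treat unweighted $L^2$ spaces.

Write $H=\sum_j\nu_je_j\otimes e_j$ with $(e_j)$ orthonormal. For the norm $\sum_n\|g_n\|_{L^2}^2/n!$, the operators $a_j^*=e_j\star$ and their adjoints satisfy $a_ja_j^*=1+a_j^*a_j$. Also $\sum_ja_j^*a_j\le n$ at level $n$, and $H\star=\frac12\sum_j\nu_j(a_j^*)^2$. For unit vectors $g$ at level $n$ and $h$ at level $n+2$, we therefore have
\begin{align*}
|\langle H\star g,h\rangle|&\le\Big(\sum_j\nu_j^2\|a_j^*g\|^2\Big)^{1/2}\Big(\sum_j\|a_jh\|^2\Big)^{1/2}\\
&\le\Big(\sum_j\nu_j^2+n\max_j\nu_j^2\Big)^{1/2}\sqrt{n+2}.
\end{align*}
The sum in the lemma is thus at most $C\sum_n\lambda^2(\|H\|+\sqrt n\,[H])\sqrt{n+2}\,y_ny_{n+2}$. Young's inequality concludes the proof.
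\end{proof}

\begin{thebibliography}{99}
\bibitem{BOS} N. Benedikter, G. de Oliveira and B. Schlein, Quantitative derivation of the Gross--Pitaevskii equation, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions, arXiv:2402.04695.
\bibitem{BJS} D. Bresch, P.-E. Jabin and J. Soler, A new approach to the mean-field limit of Vlasov--Fokker--Planck equations, \emph{Anal. PDE} 18 (2025), 1037--1064.
\bibitem{CCS} J. A. Carrillo, Y.-P. Choi and S. Salem, Propagation of chaos for the Vlasov--Poisson--Fokker--Planck equation with a polynomial cut-off, \emph{Commun. Contemp. Math.} 21 (2019).
\bibitem{Ch} S. Chandrasekhar, \emph{Principles of Stellar Dynamics}, University of Chicago Press, 1942.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$, \emph{Comm. Pure Appl. Math.} 57 (2004).
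\bibitem{De} P. Degond, Global existence of smooth solutions for the Vlasov--Fokker--Planck equation in 1 and 2 space dimensions, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 19 (1986).
\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations, arXiv:2608.04104.
\bibitem{FP} M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov--Poisson system, arXiv:2504.01471.
\bibitem{FW} X. Feng and Z. Wang, Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations, arXiv:2609.08640.
\bibitem{HJ} M. Hauray and P.-E. Jabin, Particle approximation of Vlasov equations with singular forces: propagation of chaos, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).
\bibitem{HL1} Z. He and Z. Lin, The mean-field limit for the three-dimensional Coulomb system with independent initial data, arXiv:2612.42283.
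\bibitem{HL2} Z. He and Z. Lin, The Newtonian mean-field limit with independent initial data, arXiv:2612.43694.
\bibitem{HLP} H. Huang, J.-G. Liu and P. Pickl, On the mean-field limit for the Vlasov--Poisson--Fokker--Planck system, arXiv:1804.07002.
\bibitem{JW} N. Jiang and J. Wu, Quantitative propagation of chaos for the repulsive Vlasov--Riesz--Fokker--Planck equation with rough initial data, arXiv:2610.40422.
\bibitem{LP} D. Lazarovici and P. Pickl, A mean field limit for the Vlasov--Poisson system, \emph{Arch. Ration. Mech. Anal.} 225 (2017).
\bibitem{LNSS} M. Lewin, P. T. Nam, S. Serfaty and J. P. Solovej, Bogoliubov spectrum of interacting Bose gases, \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{LPe} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991).
\bibitem{NN} P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach, arXiv:2611.25687.
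\bibitem{PPS} T. Paul, M. Pulvirenti and S. Simonella, On the size of chaos in the mean field dynamics, \emph{Arch. Ration. Mech. Anal.} 231 (2019).
\bibitem{CLT} A quantitative functional central limit theorem for kinetic Coulomb and Riesz systems with velocity diffusion, preprint, arXiv:2612.39157.
\end{thebibliography}

\end{document}
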